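\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Sep}{\mathcal S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Ample cotangent bundles and holomorphic sectional curvature]
{Ample Cotangent Bundles and Holomorphic Sectional Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every sufficiently large dimension there is a projective manifold with ample cotangent bundle which carries no Hermitian metric of nonpositive holomorphic sectional curvature. This disproves a common weakening of Kobayashi's problem on negatively curved metrics and of Griffiths' conjecture for cotangent bundles. The examples are random complete intersections of fixed degree whose codimension is slightly larger than their dimension.
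\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Negative curvature and ample cotangent bundles}

Let $X$ be a compact complex manifold. There are two classical sufficient conditions for $X$ to be Kobayashi hyperbolic: the existence of a Hermitian metric of negative holomorphic sectional curvature, and the ampleness of the cotangent bundle $\Omega_X$. They are related to two well-known questions \cite{Kob70,Gri69}.

\textbf{Kobayashi's problem}: Does a compact hyperbolic manifold carry a Hermitian metric of negative holomorphic sectional curvature?

\textbf{Griffiths' conjecture}: An ample vector bundle carries a Griffiths positive Hermitian metric.

Demailly \cite[\S 8]{Dem97} answered the first question negatively; see \cite{Div20} for an exposition and Broder--Gaussier \cite{BG26} for further examples. His obstruction is a singular curve whose tangent directions span a line bundle of nonnegative degree on its normalization. No such curve exists when $\Omega_X$ is ample.

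Griffiths' conjecture was recently disproved by Du--Xie \cite{DX26} on an abelian surface, and in \cite{OAI26} on $\PP^1\times\PP^1$. Du--Xie then raised the question of Griffiths positivity for the ample cotangent bundles of complete intersections. For $\Omega_X$, Griffiths positivity means negative bisectional curvature, which is much stronger than negative holomorphic sectional curvature. A positive answer to either question above would have implied a positive answer to the following one, which these counterexamples leave open.

\medskip
$\bullet$ \textbf{Problem.} If $\Omega_X$ is ample, does $X$ carry a Hermitian metric of negative holomorphic sectional curvature?
\medskip

The answer is yes for Finsler metrics, by Kobayashi \cite{Kob75}. For Hermitian metrics the natural test cases are complete intersections of dimension $n$ and codimension $c\ge n$. Debarre \cite{Deb05} conjectured, and Xie \cite{Xie18} and Brotbek--Darondeau \cite{BD18} proved, that the general one of large degree has ample cotangent bundle. For $c\ge2n$, Mohsen \cite{Moh18} constructed complete intersections of large degree whose induced metric has negative holomorphic sectional curvature. For $c\ge n$, Ancona--Gayet \cite{AG24} showed that this curvature is negative on most of a random complete intersection as the degree tends to infinity.

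\subsection{Main results}

We answer the Problem negatively by fixing the degree and letting the dimension grow. A \emph{random complete intersection} of degree $d$ and codimension $c$ is the zero set $X\subset\PP^N$ of $x\mapsto f(x^{\otimes d})$, where $f:S^d\C^{N+1}\to\C^c$ is a standard Gaussian linear map. It is almost surely smooth of dimension $n=N-c$.

\begin{thm}\label{main}
There is $\eta_0>0$ with the following property. Fix $0<\eta\le\eta_0$ and an integer $d$ with
\begin{equation}\label{range}
10^5\eta^{-2}\le d\le e^{1/(21\eta)}.
\end{equation}
Let $X$ be a random complete intersection of degree $d$, dimension $n$ and codimension $\lceil(1+\eta)n\rceil$. Then, with probability tending to $1$ as $n\to\infty$,
\begin{enumerate}
\item $\Omega_X$ is ample;
\item $X$ carries no $C^2$ Hermitian metric of nonpositive holomorphic sectional curvature.
\end{enumerate}
\end{thm}

Curvature always refers to the Chern connection, and no K\"ahler condition is imposed. The range \eqref{range} is nonempty for small $\eta$, so we obtain:

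\begin{cor}
For every sufficiently large $n$ there is a simply connected projective manifold $X$ of dimension $n$ such that $\Omega_X$ is ample and every Hermitian metric on $X$ has positive holomorphic sectional curvature in some direction. In particular, $\Omega_X$ has no Griffiths semi-positive Hermitian metric.
\end{cor}

Part (1) of Theorem \ref{main} does not follow from the effective forms of Debarre's conjecture in \cite{Xie18,Deng20,CR20}, which require degrees growing with $n$ or a larger codimension. We prove the form that we need in Theorem \ref{ample}. Part (2) is Theorem \ref{nometric}.

\begin{rem}
We make no attempt to estimate the smallest admissible $n$. Our method does not decide the Problem in small dimensions, nor for fixed $n$ and $d\to\infty$.
\end{rem}

The proofs rest on three ideas.

$\bullet$ Nonpositive holomorphic sectional curvature of $h$ implies inequalities which are linear in $h$. We average them against a field of separable tensors and integrate by parts. Du--Xie \cite{DX26} used such a test for Griffiths positivity. For holomorphic sectional curvature only the tensors $(v\otimes v)(v\otimes v)^*$ are available, and we have to add a first order correction.

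$\bullet$ The second fundamental form of $X$ is a system of $c>n$ quadrics in $n$ variables. It typically has no zero, but it has exponentially many approximate zeros, and in these directions the curvature of $\PP^N$ prevails. We show that they carry a measure whose fourth moment is almost the projection onto the kernel of the second fundamental form. The tool is the second moment method for planted Gaussian models, as in \cite{MRZ17}. A Hermitian metric is tested by this fourth moment alone, whereas a Finsler metric is not.

$\bullet$ For ampleness we apply holomorphic Morse inequalities on the universal family, and bound the Lelong numbers of the equilibrium metric by concentration of measure. We then remove the base points by differentiating in the parameters, following Ein--K\"uchle--Lazarsfeld \cite{EKL95}, Voisin \cite{Voi96} and Siu \cite{Siu04}.

\subsection{Notation}
We write $|\cdot|$ for Euclidean and Hilbert--Schmidt norms, $\|\cdot\|$ for operator norms, and $\re B=(B+B^*)/2$. A standard Gaussian vector has independent complex Gaussian coordinates of variance $1$ in an orthonormal basis. Throughout, $0<\eta\le1/2$ and
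\[
c=\lceil(1+\eta)n\rceil,\quad N=n+c,\quad m=\tfrac{n(n+1)}2,\quad p=n^{9/8},\quad \tau=d^{-6},\quad \rho=1-\tau .
\]
Note that \eqref{range} gives $\tau^\eta\ge3/4$. The constants $C$, and those implicit in $\lesssim$, may depend on $\eta$ and $d$ but not on $n$. We always assume that $n$ is large.

\subsection{Organization}
Section 2 collects Gaussian estimates, a bound for Lelong numbers and the integral inequality. Section 3 proves ampleness. Section 4 constructs the separable tensors, and Section 5 uses them to exclude nonpositively curved metrics.

\section{Preliminaries}

\subsection{Gaussian estimates}

\begin{lem}[\cite{Pis86,Ver18,BS10,Jan97}]\label{gauss}
Let $G$ be a standard Gaussian vector in $\C^D$. The following hold with absolute constants.
\begin{enumerate}
\item If $F$ is locally Lipschitz and $k\ge2$, then $\|F(G)-\E F(G)\|_{L^k}\le C\sqrt k\,\|\nabla F(G)\|_{L^k}$. In particular $\|\Gamma G\|_{L^k}\le|\Gamma|+C\sqrt k\|\Gamma\|$ for a linear or conjugate-linear map $\Gamma$.
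\item If a set $E$ has probability at least $1/3$, then $\dist(G,E)>t$ has probability at most $Ce^{-t^2/C}$. The same is true for the uniform measure on the sphere of radius $\sqrt D$.
\item Let $G$ be a $b\times a$ matrix. If $b\le k\le a$, then $\|GG^*/a-I\|\le C\sqrt{k/a}$ outside probability $2e^{-k}$. If $a\to\infty$ and $b/a$ converges in $(0,1)$, the extreme singular values of $G$ are $\sqrt a\pm\sqrt b+o(\sqrt a)$ in probability.
\item If $F$ is a polynomial of degree $4$ in $G,\bar G$, then $\|F\|_{L^2}\le C\|F\|_{L^1}$.
\end{enumerate}
\end{lem}

We also use the usual net argument. The norm of a $k$-linear map on $\C^n$ is at most twice its maximum over a fixed set of $(Ck)^{2nk}$ tuples of unit vectors. For fixed $k$, a bound in $L^n$ for each tuple therefore gives the same bound, up to a constant, for the norm.

\subsection{Lelong numbers along subvarieties}
We normalize Lelong numbers by $\nu(\log|z|^2,0)=1$. The first lemma is related to Klartag's tube estimate \cite{Kla18}.

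\begin{lem}\label{tube}
If $V\subset\C^D$ is an irreducible algebraic cone of codimension $b$, then $\E\dist(G,V)^2\le b$.
\end{lem}

\begin{proof}
Take a polynomial $g$ vanishing on $V_{\rm sing}$ but not on $V$, and put
\[
u_\epsilon(z)=\min_{y\in V}\big(|z-y|^2-\epsilon\log|g(y)|^2\big).
\]
For given $z$, the minimum is attained at a smooth point $y$ with $g(y)\ne0$. Choose a holomorphic map $\pi$ from a neighborhood of $z$ to $V$ such that $\pi(z)=y$ and $d\pi_z$ is the orthogonal projection onto $T_yV$. The function $|\cdot-\pi|^2-\epsilon\log|g\circ\pi|^2$ touches $u_\epsilon$ from above at $z$, and its Laplacian $\sum\partial_j\bar\partial_j$ at $z$ equals $|I-d\pi_z|^2=b$. Hence the continuous function $u_\epsilon-b|z|^2/D$ is superharmonic, and $\E u_\epsilon(G)\le u_\epsilon(0)+b$.

Now $u_\epsilon(z)\ge(1-C_g\epsilon)\dist(z,V)^2-C_g\epsilon(1+|z|^2)$ and $u_\epsilon(0)\to0$. Let $\epsilon\to0$.
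\end{proof}

\begin{lem}\label{lelong}
Let $\varphi\le0$ be a function on $\PP^{D-1}$ such that $\varphi+\mu\log|z|^2$ is plurisubharmonic on $\C^D\setminus\{0\}$. Assume that $\varphi=0$ on a set of normalized volume greater than $1/2$. If $\varphi$ has Lelong number at least $\nu>0$ along an irreducible subvariety $V$ of codimension $b\le D/6$, then $\nu\le9\mu b/D$.
\end{lem}

\begin{proof}
By Lemma \ref{tube}, the average of $\sin^2\dist(\cdot,V)$ is at most $b/D$. So there are $z$ with $\varphi(z)=0$ and $y\in V$ such that $r=\tan\dist(y,z)$ satisfies $0<r^2\le3b/D$. On the line through $y$ and $z$ take a standard affine coordinate $t$ centered at $y$. The subharmonic function $\varphi+\mu\log(1+|t|^2)$ is at most $e\mu r^2$ on $|t|^2\le er^2$, and is nonnegative at $z$, where $|t|=r$. The Schwarz lemma gives $0\le e\mu r^2-\nu$.
\end{proof}

\subsection{Separable tensors and an integral inequality}
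Let $S=S^2\C^n\subset\C^n\otimes\C^n$, so that $\dim S=m$. Write $\Pi$ for the projection onto $S$, $v^2=v\otimes v$, and $\tr_2$ for the trace over the second factor. Maps defined on $S$ are extended by zero to $S^\perp$.

\begin{defi}
The cone $\Sep$ of separable tensors is the closed convex cone generated by the operators $v^2(v^2)^*$ on $S$. For a linear map $B$ on $\C^n\otimes\C^n$ we put
\[
|B|_*=\sup\{|B(e\otimes\xi)|:\ |e|=|\xi|=1\}.
\]
\end{defi}

If $dv$ is the probability measure on the unit sphere, then $m\int v^2(v^2)^*dv=I$. Hence $\Pi(g\otimes g)\Pi\in\Sep$ for every matrix $g\ge0$. The next lemma is a symmetric version of a theorem of Gurvits--Barnum \cite{GB02}.

\begin{lem}\label{ball}
There is an absolute $c_0>0$ such that $I+R\in\Sep$ for every Hermitian $R$ with $|R|\le c_0$.
\end{lem}

\begin{proof}
By duality it suffices to show that $|B|\le C\tr B$ whenever $F(v)=\langle Bv^2,v^2\rangle\ge0$ for all $v$. For Gaussian $v$ we have $\E F=2\tr B$ and $\E F^2=4(\tr B)^2+16|\tr_2B|^2+4|B|^2$. Apply Lemma \ref{gauss}(4).
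\end{proof}

Let $(X,g)$ be a compact K\"ahler manifold with connection $\nabla$ and local unitary frames $(e_k)$. Its curvature operator $\mathcal R$ on $S^2T_X$ is given by $\langle\mathcal R(u\otimes v),u'\otimes v'\rangle=\langle R(u,\bar u')v,v'\rangle$. Let $\sigma$ be a smooth field of positive definite separable tensors on $X$, and let $\psi$ be a smooth real function with complex Hessian $\Psi\in\mathrm{End}(T_X)$. Define $\delta,J:S^2T_X\to T_X$ by
\[
\delta=\sum_k(I\otimes e_k^*)\nabla_k\sigma,\qquad J(v^2)=\partial\psi(v)\,v .
\]
For $t\in\mathbb R$ put
\begin{equation}\label{Xi}
\Xi=\tfrac14(\delta+tJ)\sigma^{-1}(\delta+tJ)^*-\tfrac t2\big(\Psi+(\tr\Psi)I\big)-\re\tr_2(\mathcal R\sigma).
\end{equation}

\begin{pro}\label{test}
If $\Xi$ is negative definite at every point, then $X$ has no $C^2$ Hermitian metric of nonpositive holomorphic sectional curvature.
\end{pro}

\begin{proof}
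Let $h$ be such a metric, viewed as a positive endomorphism by means of $g$. For each holomorphic disc $\gamma$, the function $|\gamma'|_h^2$ is subharmonic. We compute its Laplacian with the connection of $g$. Since $v=\gamma'(0)$ and $w=\nabla_{\gamma'}\gamma'(0)$ are arbitrary,
\[
\re\langle(\nabla_v\nabla_{\bar v}h)v,v\rangle+2\re\langle(\nabla_{\bar v}h)w,v\rangle+\langle hw,w\rangle-\re\langle hR(v,\bar v)v,v\rangle\ge0
\]
for all $v,w$. Take $w=Wv^2$ with $W=\frac12(\delta+tJ)\sigma^{-1}$. The inequality is then linear in $v^2(v^2)^*$, so we may replace this tensor by $\sigma$. Now integrate over $X$. After integration by parts the first term is
\[
-\re\int_X\sum_l\tr\big(\nabla_{\bar l}h\circ\delta(\cdot\otimes e_l)\big),
\]
which cancels the contribution of $\delta$ to the second term. What remains of the second term is
\[
t\re\int_X\sum_l\tr\big(\nabla_{\bar l}h\circ J(\cdot\otimes e_l)\big)=-\frac t2\int_X\tr\big(h(\Psi+(\tr\Psi)I)\big).
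\]
The last two terms are $\tr(hW\sigma W^*)$ and $-\re\tr(h\tr_2(\mathcal R\sigma))$. Thus $\int_X\tr(h\,\Xi)\ge0$, a contradiction.
\end{proof}

\section{Ampleness in bounded degree}

\begin{thm}\label{ample}
Let $d\ge10^5\eta^{-2}$. For large $n$, a general complete intersection of $c$ hypersurfaces of degree $d$ in $\PP^N$ has ample cotangent bundle.
\end{thm}

We use three facts about a $\mathbb Q$-line bundle $L$ with smooth curvature form $\Theta$ on a projective manifold. Put $\varphi=\sup\{u\le0:\ u\text{ is $\Theta$-plurisubharmonic}\}$.
\begin{enumerate}
\item[(a)] The volume of $L$ is at least the integral of $\Theta^{\rm top}$ over the set where $\Theta$ has at most one negative eigenvalue \cite{Dem85}.
\item[(b)] If $L$ is big, its volume is the integral of $\Theta^{\rm top}$ over $\{\varphi=0\}\cap\{\Theta>0\}$ \cite[Theorem 1.1 and Corollary 1.3]{Ber09}.
\item[(c)] If $L$ is big, the Lelong number of $\varphi$ at a point is the infimum of $\mathrm{mult}(s)/k$ at that point, over all $k$ and all nonzero $s\in H^0(kL)$ \cite[\S5]{Bou04}.
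\end{enumerate}

\begin{proof}[Proof of Theorem \ref{ample}]
Let $F$ be the manifold of pairs $(x,\ell)$, where $\ell\subset\PP^N$ is a line and $x\in\ell$. Let $H$ and $\Lambda$ be the pull-backs to $F$ of the hyperplane and Pl\"ucker classes. Then $F=\PP(T_{\PP^N})$, the tautological class is $\Lambda-2H$, and $\Lambda+H$ is ample.

Let $S_d$ be the space of forms of degree $d$, with the norm of $(S^d\C^{N+1})^*$. Let $M\subset F\times S_d$ be the bundle of forms whose restriction to $\ell$ vanishes twice at $x$, and let $D$ be the rank of $M^{\oplus c}$. Consider
\[
\mathcal P=\PP(M^{\oplus c})\subset F\times\PP(S_d^{\oplus c}),
\]
and let $U$ be the hyperplane class of the second factor. The fiber $Z_f$ of $\mathcal P$ over a general $f$ is $\PP(T_X)$ for $X=\{f=0\}$. It has dimension $2n-1\le N$. Put
\[
L=\Lambda-8H+\mu U,\qquad \mu=\frac D{18N},
\]
and let $\Theta$ be the curvature form of the standard metric on $L$.

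\medskip\noindent{\bf Step One: The form $\Theta$ is positive at most points.}\medskip

By unitary invariance we may work over $x=[e_0]$, $\ell=\langle e_0,e_1\rangle$, and take $f$ uniformly distributed on the sphere of radius $\sqrt D$ in the fiber of $M^{\oplus c}$. A tangent vector to $F$ is given by $\dot e_0=u_1e_1+u$ and $\dot e_1=w$, with $u,w\perp e_0,e_1$.

The form $\Theta$ is the direct sum of $\mu$ times the Fubini--Study form of the fiber and the horizontal form
\[
\theta=\theta_0+\frac{|\beta f|^2}{18N},\qquad \theta_0=|u|^2+|w|^2-8(|u_1|^2+|u|^2),
\]
where $\beta$ is the second fundamental form of $M^{\oplus c}$ in the trivial bundle. The orthonormal functionals $f(e_0)$ and $d^{-1/2}\partial_{e_1}f(e_0)$ define $M$. Differentiating them gives
\[
|\beta f|^2=d\,|Au|^2+\big|Aw+\sqrt{d-1}\,(\sqrt2\,u_1b+Bu)\big|^2 .
\]
Here $b\in\C^c$, the matrices $A,B$ have size $c\times(N-1)$, and all their entries are distinct orthonormal coordinates of $f$. Up to a common factor $1+o(1)$ they are standard Gaussian.

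Consider the $2c\times N$ matrix of $(u_1,u)\mapsto(Au,\sqrt2u_1b+Bu)$. By unitary invariance of its last $N-1$ columns, its singular values are distributed as those of a Gaussian matrix whose first column is multiplied by $1+o(1)$. Since $\sqrt{2c/N}-1\ge\eta/8$, Lemma \ref{gauss}(3) shows that with probability $1-o(1)$ they exceed $\eta\sqrt N/10$, and that $\|A\|\le3\sqrt N$. Using $|y+y'|^2\ge\frac12|y|^2-|y'|^2$, we get on this event
\begin{equation}\label{pos}
\theta\ge\tfrac12|w|^2+\Big(\frac{(d-1)\eta^2}{3600}-8\Big)(|u_1|^2+|u|^2),\qquad\text{so}\quad\theta\ge\tfrac12I .
\end{equation}

\medskip\noindent{\bf Step Two: The envelope $\varphi$ vanishes at most points.}\medskip

Choose a smooth nondecreasing function $\chi$ on $\mathbb R$ which is constant for $s\le0$, satisfies $\chi(s)\ge\log s$ for $s>0$, and equals $\log s$ for $s\ge1/2$. Put $\Phi=\tr\chi(\theta)$. Write $\theta=\theta_0+K^*K$, where $K$ is linear in $f$ and $|K|\lesssim N^{-1/2}|f|$. The gradient of $\Phi$ with respect to $K$ has squared norm
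\[
4\tr\big(\chi'(\theta)^2(\theta-\theta_0)\big)\le4\tr\big(\chi'(\theta)^2(\theta+8)\big)\lesssim N .
\]
So $\Phi$ is $C$-Lipschitz in $f$. By Lemma \ref{gauss}(2), $\Phi-\E\Phi$ has Gaussian tails uniformly in $n$.

On the event \eqref{pos} we have $\det\theta=e^\Phi$. On the event $E_1$ that $\theta$ has exactly one negative eigenvalue we have $|\det\theta|\lesssim e^\Phi$, because $\theta\ge-8I$. Since $E_1$ has probability $o(1)$, the Cauchy--Schwarz inequality gives $\E(|\det\theta|1_{E_1})=o(e^{\E\Phi})$. By (a), $L$ is big. Comparing (a) with (b), we obtain
\[
\E\big(\det\theta\;1_{\{\theta>0,\ \varphi<0\}}\big)\le\E(|\det\theta|1_{E_1})=o(e^{\E\Phi}).
\]
Together with \eqref{pos} and the tail bound for $\Phi$, this shows that $\varphi=0$ with probability $1-o(1)$ on each fiber of $\mathcal P\to F$.

\medskip\noindent{\bf Step Three: Remove the base points.}\medskip

By Siu's semicontinuity theorem, the set $V\subset\mathcal P$ where $\varphi$ has Lelong number at least $1$ is a subvariety. By (c) it is invariant under $GL_{N+1}$, which acts transitively on $F$. Suppose that $V$ has a component of codimension $b\le N$. Lelong numbers do not decrease under restriction, so Lemma \ref{lelong} on a fiber gives $1\le9\mu b/D\le1/2$, which is absurd. Hence $V$ has codimension greater than $N$ and misses the general $Z_f$.

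Let $z$ be a point of such a $Z_f$. By (c), some section of some $kL$ has multiplicity less than $k$ at $z$. Regard it as a section of $k(\Lambda-8H)$ on the total space of $M^{\oplus c}$.

Let $x^\perp$ and $\ell^\perp$ be the bundles of linear forms vanishing on $x$ and $\ell$. Then $x^\perp(H)$ and $\ell^\perp(\Lambda)$ are globally generated, and $M$ is a quotient of
\[
(\ell^\perp\otimes S_{d-1})\oplus(x^\perp\otimes x^\perp\otimes S_{d-2}).
\]
So $M(\Lambda+2H)$ is globally generated. Its sections give vertical derivatives, each of which adds the twist $\Lambda+2H$. The Lie algebra $\mathfrak{gl}_{N+1}$ acts by first order operators which add no twist. The symbols of these operators span every tangent space. Applying fewer than $k$ of them, we get a section of $k(\Lambda-8H)+j(\Lambda+2H)$, with $j\le k$, which does not vanish at $(z,f)$.

Since $\Lambda+2H$ is globally generated, $z$ is not a base point of $2k(\Lambda-3H)$ on $Z_f$. Thus $\Lambda-3H$ is nef on $Z_f$, and $\Lambda-2H=\frac34(\Lambda-3H)+\frac14(\Lambda+H)$ is ample there.
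\end{proof}

\section{Separable tensors associated to a system of quadrics}

In this section $\tau^\eta\ge3/4$, and $Q:S\to\C^c$ is a standard Gaussian map with rows $Q^a$. For a unit vector $e$ we write $Q_e=Q(e\otimes\cdot)$.

\subsection{Approximate separability}

\begin{pro}\label{sep}
The distance from $(1+\tau)I-\frac\rho mQ^*Q$ to $\Sep$, measured in the norm $|\cdot|_*$, has $L^p$ norm at most $C/n$.
\end{pro}

\begin{proof}
\noindent{\bf Step One: A second moment computation.}\medskip

For a unit vector $v$ put $\beta_a(v)=|Q^av^2|^2-1$ and
\[
W_v=\tau^{-c}\exp\big(-(\tau^{-1}-1)|Qv^2|^2\big)=\prod_{a=1}^c\ \sum_{k\ge0}\rho^kL_k(|Q^av^2|^2),
\]
where the $L_k$ are the Laguerre polynomials. Write
\[
W_v=1-\rho\sum_a\beta_a(v)+\rho^2\sum_{a<b}\beta_a(v)\beta_b(v)+r_v .
\]
Integrating against $m\,v^2(v^2)^*dv$ and using $W_v\ge0$, we get correspondingly
\begin{equation}\label{exp}
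I-\rho\Phi_1+\rho^2\Phi_2+R\in\Sep .
\end{equation}

For unit vectors $v,v'$ let $q=|\langle v,v'\rangle|^2$ and $x=\rho^2q^2$. The Gaussians $Q^av^2$ and $Q^av'^2$ have correlation of modulus $q$. Hence $\E L_j(|Q^av^2|^2)L_k(|Q^av'^2|^2)$ equals $q^{2k}$ if $j=k$ and vanishes otherwise. It follows that
\[
\E r_vr_{v'}=(1-x)^{-c}-1-cx-\tbinom c2x^2\le cx^2+(c+2)^3x^3(1-x)^{-c-3}.
\]
For independent uniform $v,v'$, the variable $q$ has density $(n-1)(1-q)^{n-2}$ on $[0,1]$. There we have
\[
\frac{1-q}{1-x}\le\frac1{1+q}\le2^{-q},\qquad 1-x\ge1-\rho q\ge\tau^q .
\]
Thus $(1-q)^{n-2}(1-x)^{-c-3}\lesssim(2\tau^\eta)^{-nq}\le(3/2)^{-nq}$. The inner product of $v^2(v^2)^*$ and $v'^2(v'^2)^*$ is $q^2$, so
\begin{equation}\label{second}
\E|R|^2\lesssim n^5\int_0^1(nq^6+n^3q^8)(3/2)^{-nq}\,dq\lesssim\frac1n,\qquad
\E|\Phi_2|^2=m^2\tbinom c2\E q^6\lesssim1 .
\end{equation}

\medskip\noindent{\bf Step Two: The structure of $\Phi_1$ and $\Phi_2$.}\medskip

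We claim that
\begin{equation}\label{structure}
-\rho\Phi_1+\rho^2\Phi_2=-\frac\rho mQ^*Q+\Pi(y\otimes I)\Pi+Z,\qquad \E\|y\|\lesssim n^{-1/2},\quad\E|Z|_*\lesssim n^{-1},
\end{equation}
with $y$ and $Z$ Hermitian.

Split the rows of $Q$ into two blocks $Q',Q''$ with $c',c''$ rows. Put $B'=(Q'^*Q'-c'I)/m$ and $b'=\tr_2B'$, and define $B'',b''$ likewise. In every fixed $L^k$ we have
\begin{equation}\label{basic}
\|Q'\|\lesssim n,\quad\sup_e\|Q'_e\|\lesssim n^{1/2},\quad\|Q'Q''^*\|\lesssim n^{3/2},\quad|\tr B'|+\|b'\|+|B'|_*\lesssim n^{-1/2}.
\end{equation}
Indeed, the first three bounds follow from Lemma \ref{gauss}(1) and nets, after conditioning on $Q''$ for the third. The first two imply the bound for $|B'|_*$. The variance of $\tr B'$ is $c'/m$. Finally $\langle b'e,e\rangle=(|Q'_e|^2-\E|Q'_e|^2)/m$ has $L^n$ norm $O(n^{-1/2})$ by Lemma \ref{gauss}(1), and we use a net.

Recall that $\int v^{\otimes k}(v^{\otimes k})^*dv$ is the sum of all permutations of the $k$ factors, divided by $n(n+1)\cdots(n+k-1)$. For $k=4$ and $B=(Q^*Q-cI)/m$ this gives
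\[
\Phi_1=\frac{n(n+1)}{(n+2)(n+3)}\big(B+4\Pi(\tr_2B\otimes I)\Pi+(\tr B)I\big).
\]
By \eqref{basic} with $Q'=Q$, the term $-\rho\Phi_1$ has the form of the right hand side of \eqref{structure}.

Next, $\sum_{a<b}\beta_a\beta_b$ is the average of $2m^2\langle B'v^2,v^2\rangle\langle B''v^2,v^2\rangle$ over all splittings. By the case $k=6$, $\Phi_2$ is an average of sums of contractions of $B'\otimes B''$, with a bounded number of terms and bounded coefficients. The contractions which join a free input directly to a free output add up to $\Pi(y_2\otimes I)\Pi$ with $y_2$ Hermitian. Call the sum of the others $Z_2$. Up to composing with $\Pi$ and exchanging the two blocks, the others are
\[
(\tr B'')B',\qquad B'(b''\otimes I),\qquad(b''\otimes I)B',\qquad b'\otimes b'',\qquad B'B'',\qquad T,
\]
where $T^{ik}_{jl}=\sum_{r,s}(B')^{ir}_{js}(B'')^{ks}_{lr}$ and upper indices are outputs. By \eqref{basic} the first five satisfy $\E|\cdot|_*\lesssim1/n$. For example, the main part of $B'B''(e\otimes\xi)$ is $m^{-2}Q'^*(Q'Q''^*)Q''_e\xi$.

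To treat $T$, fix unit vectors $e,\xi$, condition on $Q'$, and let $\lambda=1+\sup_e\|Q'_e\|^2/n$. View $U^i_{rs}=\sum_j(B')^{ir}_{js}e^j$ as an $n\times n^2$ matrix. Pairing the index $i$ with a unit vector $e'$ gives the $n\times n$ matrix $m^{-1}(Q'_{e'})^*Q'_e$ minus its mean, of operator norm $O(\lambda/n)$. Therefore $\|U\|\lesssim\lambda n^{-1/2}$ and $|U|\lesssim\lambda$.

The entries of $B''$ in an orthonormal basis of $S$ are centered and uncorrelated, with variance $c''/m^2$. So
\[
\E_{Q''}|T(e\otimes\xi)|^2\le c''m^{-2}n|U|^2\lesssim\lambda^2n^{-2}.
\]
Varying in turn the two factors of $Q''^*Q''$, we see that the gradient of $|T(e\otimes\xi)|$ in $Q''$ is at most $m^{-1}(|U|\|Q''_\xi\|+\|U\|\|Q''\|)$. This has $L^n$ norm $O(\lambda n^{-3/2})$. By Lemma \ref{gauss}(1), $T(e\otimes\xi)$ has conditional $L^n$ norm $O(\lambda/n)$, and a net gives $\E|T|_*\lesssim1/n$.

Hence $\E|Z_2|_*\lesssim1/n$. Since $|Z_2|\le n|Z_2|_*$ and $|\Pi(y_2\otimes I)\Pi|^2\ge\frac n4|y_2|^2$, \eqref{second} gives $\E|y_2|\lesssim n^{-1/2}$. This proves \eqref{structure}.

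\medskip\noindent{\bf Step Three: Absorb the errors.}\medskip

Let $E$ be an event of probability at least $1/2$ on which
\[
\|Q\|\lesssim n,\qquad\|y\|+|R|\lesssim n^{-1/2},\qquad|Z|_*\lesssim n^{-1}.
\]
On $E$ the matrix $g=I-y/\tau$ is positive. Adding $\frac\tau2\Pi(g\otimes g)\Pi\in\Sep$ to \eqref{exp} cancels $\Pi(y\otimes I)\Pi$ and gives
\[
\Big(1+\frac\tau2\Big)I-\frac\rho mQ^*Q+Z'+R\in\Sep,\qquad Z'=Z+\frac1{2\tau}\Pi(y\otimes y)\Pi,\qquad|Z'|_*\lesssim\frac1n .
\]
If $Q\in E$ and $|\tilde Q-Q|\le\alpha n$ with $\alpha\le1$, then $|\tilde Q^*\tilde Q-Q^*Q|/m\lesssim\alpha$. For a small fixed $\alpha$, Lemma \ref{ball} shows that the remaining $\frac\tau2I$ absorbs both this difference and $R$. Thus $(1+\tau)I-\frac\rho m\tilde Q^*\tilde Q+Z'\in\Sep$.

By Lemma \ref{gauss}(2), the distance in question is at most $C/n$ outside probability $Ce^{-n^2/C}$. It never exceeds $2+\|Q\|^2/m$, which is bounded in $L^{2p}$. The proposition follows.
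\end{proof}

\subsection{A smooth selection}
We write $\partial\Delta(Q)[\dot Q]$ for the complex-linear part of the differential of a map $\Delta$.

\begin{pro}\label{smooth}
There is a smooth $U(n)$-equivariant map
\[
\Sigma(Q)=(1+2\tau)I-\frac{\rho^2}mQ^*Q+\Delta(Q)\ \in\ \tau I+\Sep,
\]
whose derivatives of order at most $2$ are bounded by $n^C$ on $\{|Q|\le n^2\}$, with the following property. For a unit vector $e$ and $\dot Q=(\dot Q_1,\dots,\dot Q_n)$ put
\[
\Gamma_e(\dot Q)=\sum_k\big(\partial\Delta(Q)[\dot Q_k]\big)^*(e\otimes e_k).
\]
Then, outside probability $e^{-p}$, we have for all $e$
\[
|\Delta(Q)|_*\lesssim n^{-1},\qquad\|\Gamma_e\|\lesssim n^{-1},\qquad|\Gamma_e|\lesssim n^{-1/2}.
\]
\end{pro}

\begin{proof}
Choose measurably a nearest point $\Sigma_0(Q)=(1+\tau)I-\frac\rho mQ^*Q+\Delta_0(Q)$ of $\Sep$ in the norm $|\cdot|_*$. Averaging over $U(n)$, we may assume that it is equivariant. With $G$ an independent copy of $Q$, put
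\[
\Sigma(Q)=\tau I+\E_G\,\Sigma_0(\sqrt\rho\,Q+\sqrt\tau\,G).
\]
Smoothness and the polynomial bounds follow by differentiating the Gaussian kernel.

Below, $\Delta_0$ is evaluated at $\sqrt\rho\,Q+\sqrt\tau\,G$, which is again standard Gaussian. By Proposition \ref{sep}, $\epsilon(Q)=(\E_G|\Delta_0|_*^2)^{1/2}$ has $L^p$ norm $O(1/n)$. So $\epsilon(Q)\lesssim1/n$ outside probability $e^{-p}$. Since $\Delta(Q)=\E_G\Delta_0-\frac{\rho\tau c}mI$, the first bound follows.

Gaussian integration by parts gives
\[
\Gamma_e(\dot Q)=\sqrt{\rho/\tau}\;\E_G\,\Delta_0(e\otimes\xi),\qquad\xi=\sum_k\overline{\langle\dot Q_k,G\rangle}\,e_k .
\]
As $\E|\xi|^2=|\dot Q|^2$, we get $\|\Gamma_e\|\lesssim\epsilon(Q)$. Bessel's inequality for the coordinates of $G$ gives $|\Gamma_e|^2\lesssim\sum_k\E_G|\Delta_0(e\otimes e_k)|^2\le n\,\epsilon(Q)^2$.
\end{proof}

\section{Non-existence of nonpositively curved metrics}

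\begin{thm}\label{nometric}
Let $\eta$ be smaller than an absolute constant and let $d$ satisfy \eqref{range}. With probability tending to $1$ as $n\to\infty$, the random complete intersection $X$ has no $C^2$ Hermitian metric of nonpositive holomorphic sectional curvature.
\end{thm}

We apply Proposition \ref{test} to the Fubini--Study metric. The manifold $X$ may have points at which it is nearly singular and its curvature is very large. The function $\psi$ serves to control these points.

\begin{proof}
\noindent{\bf Step One: The geometry of $X$ in terms of jets.}\medskip

In the affine coordinates given by a unitary frame at $x\in\PP^N$, the equation of $X$ is $\sum_k\binom dk^{1/2}f_k(z^{\otimes k})=0$. For a fixed frame, the maps $f_k:S^k\C^N\to\C^c$ are independent and standard Gaussian.

By a net, with probability $1-o(1)$ the $d$-linear map $f$ has norm at most an absolute multiple of $d\sqrt n$. We work on this event. Then, for all frames,
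\begin{equation}\label{global}
|f_2(e\otimes\xi)|\le C_0d^2\sqrt n\,|e||\xi|
\end{equation}
with $C_0$ absolute. Moreover $\|f_1\|\le n/2$, and $f_1,f_2,f_3$ are bounded by $n^C$ and are $n^C$-Lipschitz functions of the frame.

At $x\in X$ put $A=f_1$, $P=\ker A=T_xX$, $Y=A^+:=A^*(AA^*)^{-1}$ and $Q=f_2|_{S^2P}$. For the metric $g$ with potential $\log(1+|z|^2)$, the second fundamental form and the Gauss equation are
\begin{equation}\label{II}
\II=-\sqrt{2(d-1)}\,YQ,\qquad\mathcal R=2I-\II^*\II .
\end{equation}
Up to a constant, $Q$ is the composition of $\II$ with the isomorphism $df:N_X\to\mathcal O(d)^{\oplus c}$. By the Codazzi equation it is a holomorphic section of $S^2\Omega_X\otimes\mathcal O(d)^{\oplus c}$. Its covariant derivative is $\nabla_kQ=\dot Q'_k+\dot Q''_k$, where
\begin{equation}\label{dQ}
\begin{aligned}
\dot Q'_k(u\otimes u')&=\sqrt{3(d-2)}\,f_3(e_k\otimes u\otimes u'),\\
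\dot Q''_k(u\otimes u')&=f_2\big(\II(e_k\otimes u)\otimes u'\big)+f_2\big(\II(e_k\otimes u')\otimes u\big).
\end{aligned}
\end{equation}
By equivariance, $\sigma=\Sigma(Q)$ is a well-defined smooth field of separable tensors on $X$, and $\sigma\ge\tau I$. Since $Q$ is holomorphic, $\nabla_k\sigma=\partial\Sigma(Q)[\nabla_kQ]$. According to \eqref{dQ} we split $\delta=\delta'+\delta''$. Note that $\delta''$ is linear in $Y$.

Let $\psi=\log\det AA^*$. Up to a constant it is $\log|df^1\wedge\dots\wedge df^c|^2$, so the Poincar\'e--Lelong formula and \eqref{II} give
\begin{equation}\label{psi}
\langle\Psi u,u\rangle=|\II(u\otimes\cdot)|^2-c(d-1)|u|^2 .
\end{equation}
Also $\partial\psi(u)=\sqrt{2(d-1)}\tr\big(f_2(u\otimes\cdot)Y\big)$. Hence $|\partial\psi|\lesssim n|Y|$ by \eqref{global}.

Finally, if $s_1,\dots,s_c$ are the singular values of $A$, put
\[
\kappa_0=\sum_j\min(s_j^{-2},16/n)\le32,\qquad\kappa_1=|Y|^2-\kappa_0\ge0 .
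\]
Then $\|Y\|^2\le16/n+\kappa_1$. In the next two steps we show that, with probability $1-o(1)$, the following hold at every point of $X$:
\begin{gather}
\|QQ^*/m-I\|\lesssim\frac{\sqrt p}n,\quad|\Delta(Q)|_*\lesssim\frac1n,\quad\|\delta'\|\lesssim1,\quad\|\delta''\|\lesssim|Y|+\sqrt p\,\|Y\|,\label{est}\\
\kappa_0\ge\frac cn-C\frac{\sqrt p}n.\label{kappa}
\end{gather}

\medskip\noindent{\bf Step Two: The estimates in a fixed frame.}\medskip

Fix a frame. Call a pair $(P,Y)$ a \emph{datum} if $P\subset\C^N$ is an $n$-plane and $Y:\C^c\to P^\perp$ is linear. For any datum, the formulas above define $Q,\II,\delta',\delta''$ from $f_2$ and $f_3$. We claim that, for a fixed datum, the probability that \eqref{global} holds and \eqref{est} fails is at most $C^ne^{-p}$.

By Lemma \ref{gauss}(3), outside probability $3e^{-p}$ we have the first bound in \eqref{est} and the conclusions of Proposition \ref{smooth}. Condition on such a $Q$ which also satisfies $\sup_e\|Q_e\|\lesssim\sqrt n$. For a unit vector $e$,
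\[
\delta^*e=(\Gamma^0_e+\Gamma_e)(\dot Q'+\dot Q''),\qquad\Gamma^0_e(\dot Q)=-\frac{\rho^2}m\sum_k\dot Q_k^*Q_ee_k .
\]
We have $\|\Gamma_e^0\|\le|Q_e|/m\lesssim1/n$ and $|\Gamma^0_e|\le|Q_e|/\sqrt m\lesssim1$. The Gaussian vector $\dot Q'$ is centered and has covariance at most $CI$. By Lemma \ref{gauss}(1), $\delta'^*e$ has bounded $L^p$ norm.

The vector $\dot Q''$ is the image of the restriction of $f_2$ to $P^\perp\otimes P$, which is independent of $Q$, under a linear map $\mathcal L$ with $\|\mathcal L\|\le2\|\II\|\lesssim n\|Y\|$. Hence
\[
\|(\Gamma_e^0+\Gamma_e)\mathcal L\|\lesssim\|Y\|,\qquad|\Gamma_e\mathcal L|\lesssim\sqrt n\,\|Y\| .
\]
Up to conjugation and symmetrization, the $(j,l)$ entry of $\Gamma_e^0(\dot Q'')$ is a bounded multiple of
\[
\frac1m\sum_{a,\nu}(f_2)^a_{\nu l}\sum_k\overline{(Q_e)^a_k}\,\II^\nu_{kj}.
\]
Therefore $|\Gamma^0_e\mathcal L|^2\lesssim nm^{-2}\|Q_e\|^2|\II|^2\lesssim|Y|^2$. By Lemma \ref{gauss}(1), $\delta''^*e$ has $L^p$ norm $O(|Y|+\sqrt p\|Y\|)$. Markov's inequality and a net in $e$ prove the claim.

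We turn to $A=f_1$. Since $\sqrt N-\sqrt c\ge(\sqrt3-\sqrt2)\sqrt n$, Lemma \ref{gauss} shows that $\min s_j\ge\sqrt n/4$ outside probability $Ce^{-n/C}$. Each diagonal entry of $(AA^*)^{-1}$ is the reciprocal of a Gamma variable of parameter $n+1$. So $\sum s_j^{-2}$ has mean $c/n$ and bounded $L^2$ norm, whence $\E\kappa_0=c/n+O(e^{-n/C})$. The vector of singular values is a $1$-Lipschitz function of $A$, so $\kappa_0$ is $C/n$-Lipschitz. Thus \eqref{kappa} holds outside probability $e^{-p}$.

Put $k=\lceil\log^2n\rceil$. A matrix with $k$ singular values below $1$ is at distance at least $\sqrt k(\sqrt n/4-1)$ from $\{\min s_j\ge\sqrt n/4\}$. By Lemma \ref{gauss}(2), $A$ has at most $k$ singular values below $1$ outside probability $Ce^{-kn/C}$.

\medskip\noindent{\bf Step Three: The estimates at every point.}\medskip

By homogeneity it suffices to prove \eqref{est} with $Y$ replaced by $Y/\|Y\|$. For data with $\|Y\|=1$, all quantities in \eqref{est} are $n^C$-Lipschitz functions of $f_2$, $f_3$ and the datum. Here we use Proposition \ref{smooth}, and we identify $P$ with its orthogonal projection. So it is enough to approximate the jets and the datum within $n^{-C_1}$, for a fixed large $C_1$.

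Choose $e^{Cn\log n}$ frames such that every point of $\PP^N$ has a frame whose jets $f_1,f_2,f_3$ are within $\epsilon=n^{-C_1-3}$ of those of a chosen frame. By Step Two, with probability $1-o(1)$, in each chosen frame the matrix $A_0=f_1$ satisfies \eqref{kappa} and has at most $k$ singular values below $1$. In particular \eqref{kappa} holds everywhere.

Fix a chosen frame and condition on such an $A_0$, with $\|A_0\|\le n/2$. Let
\[
\mathcal K=\big\{(\ker A,\ A^+/\|A^+\|):\ A\text{ surjective},\ \|A-A_0\|\le\epsilon\big\}.
\]
We claim that $\mathcal K$ contains an $n^{-C_1}$-net with at most $e^{Ckn\log n}$ elements.

Let $A_1$ be obtained from $A_0$ by raising the singular values below $1$ to $1$. For $A$ as in $\mathcal K$ put $\tilde A=A+A_1-A_0$. Then $\tilde A^+$ and $\tilde A^+\tilde A$ are within $C\epsilon$ of $A_1^+$ and $A_1^+A_1$. Since $A-\tilde A$ has rank at most $k$, the matrices $A^+-\tilde A^+$ and $A^+A-\tilde A^+\tilde A$ have rank at most $4k$. Also $\|A^+\|\ge1/n$. Hence every element of $\mathcal K$ is within $Cn\epsilon$ of a pair
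\[
(I-A_1^+A_1+R_1,\ sA_1^++R_2),\qquad0\le s\le n,\quad\operatorname{rank}R_i\le4k,\quad\|R_i\|\le Cn .
\]
These pairs are parametrized polynomially by $O(kn)$ variables of polynomial size, and the claim follows.

The jets $f_2,f_3$ are independent of $A_0$, so Step Two applies to each element of the net. The total probability of failure, over all chosen frames and all data, is at most $e^{Ckn\log n}C^ne^{-p}=o(1)$. Thus \eqref{est} holds at every point of $X$.

\medskip\noindent{\bf Step Four: The tensor $\Xi$ is negative.}\medskip

Take $t=n^{-3/4}$ in \eqref{Xi}, and let $e$ be a unit tangent vector. By \eqref{est} and $\|J\|\le|\partial\psi|\lesssim n|Y|$, the first term of $\Xi$ has norm at most
\begin{equation}\label{one}
C\big(1+|Y|^2+p\|Y\|^2+n^{1/2}|Y|^2\big)\le C(n^{1/2}+p\kappa_1).
\end{equation}
By \eqref{II} and \eqref{est}, $|\II|^2\ge(d-1)n^2(1-C\sqrt p/n)(\kappa_0+\kappa_1)$. So \eqref{psi} and \eqref{kappa} give $\tr\Psi\ge n^2\kappa_1-Cn\sqrt p$, and $\Psi\ge-Cn\,I$. The second term of $\Xi$ is therefore at most
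\begin{equation}\label{two}
-\tfrac12n^{5/4}\kappa_1+Cn^{13/16}.
\end{equation}

By \eqref{II}, the third term evaluated at $e$ is
\[
-2\langle(\tr_2\sigma)e,e\rangle+2(d-1)\re\sum_k\big\langle YQ\sigma(e\otimes e_k),YQ_ee_k\big\rangle .
\]
Here $\langle(\tr_2\sigma)e,e\rangle\ge\frac{n+1}2-|Q_e|^2/m-n|\Delta|_*\ge\frac n2-C$. Moreover
\[
Q\sigma=KQ+Q\Delta,\qquad K=(1+2\tau)I-\frac{\rho^2}mQQ^*,\qquad\|K\|\le5\tau .
\]
By \eqref{global} and $\tau=d^{-6}$, the contribution of $KQ$ is at most
\[
10d\tau|Y|^2\|Q_e\|^2\le10C_0^2d^{-1}n(32+\kappa_1)\le\frac n2+n\kappa_1,
\]
provided that $d\ge640C_0^2$. This holds by \eqref{range} when $\eta$ is smaller than an absolute constant. The contribution of $Q\Delta$ is at most
\[
C\|Y\|\|Q\|\sqrt n\,|\Delta|_*\,|Y|\|Q_e\|\lesssim n\|Y\||Y|\le p\|Y\|^2+\frac{n^2}p|Y|^2\lesssim n^{7/8}+p\kappa_1 .
\]
Adding these bounds to \eqref{one} and \eqref{two}, we obtain
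\[
\langle\Xi e,e\rangle\le-\frac n2+Cn^{7/8}+\Big(Cn^{9/8}-\frac12n^{5/4}\Big)\kappa_1<0
\]
at every point of $X$. Proposition \ref{test} completes the proof.
\end{proof}

A random $f$ almost surely lies in the Zariski open set given by Theorem \ref{ample}. Hence Theorems \ref{ample} and \ref{nometric} together prove Theorem \ref{main}.

\end{document}
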